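\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}

\begin{document}
\title{A local limit theorem for products of random unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

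\begin{abstract}
We find the asymptotic density of the product of two independent random matrices, each uniformly distributed on a conjugacy class of $SU(N)$. It is assumed that the multiplicative free convolution of the two limiting spectral distributions has a density bounded away from zero, and that their largest atoms have total mass less than one. Once the eigenvalues are unfolded by the distribution function of the free convolution, the law of the product and the Haar measure are mutually contiguous. Their likelihood ratio is asymptotic to the exponential of an explicit quadratic form in the traces of powers. As a consequence, the product obeys the Fyodorov--Hiary--Keating asymptotics up to a tight error. We also recover free entropy from the density, and determine exactly when a fixed number of steps in a conjugacy class approximates the Haar measure in total variation.
\end{abstract}

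\maketitle

\section{introduction}

Let $A$ and $B$ be independent random matrices, each uniformly distributed on a conjugacy class of $SU(N)$. Suppose that their spectral distributions $\mu_{1,N}$ and $\mu_{2,N}$ tend weakly to laws $\mu_1$ and $\mu_2$ on the unit circle $\T$. By asymptotic freeness \cite{V91}, the spectral distribution of $C=AB$ tends to the multiplicative free convolution $\nu=\mu_1\boxtimes\mu_2$. Since \cite{BV} it has been known that weak limit theorems in free probability often come with convergence of densities. For $\boxtimes$ this was shown by Anshelevich, Wang and Zhong \cite{AWZ}, who deduced convergence of free entropy and the universality of the Haar measure on $\T$; see \cite{BWZ,BHWZ} for later extensions. These results concern one-dimensional densities, obtained after $N$ has been sent to infinity. Our aim is a local limit theorem for the matrices themselves, that is, an asymptotic formula for the joint density of all the eigenvalues of $C$.

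Assume that $\nu$ has a density bounded away from zero, and that $\mu_1(\{\zeta\})+\mu_2(\{\zeta'\})<1$ for all $\zeta,\zeta'\in\T$. Apply to the eigenvalues of $C$ an orientation-preserving diffeomorphism of $\T$ which carries $\nu_N=\mu_{1,N}\boxtimes\mu_{2,N}$ to the uniform law, and then a small rotation which restores the determinant. Our main result (Theorem \ref{thm:main}) states that the resulting matrix has the density
\[
\det(I+\cK)^{-1/2}\exp\Big(\tfrac12\big\langle \cK(I+\cK)^{-1}T(g),T(g)\big\rangle\Big)+o(1)
\]
relative to the Haar measure $dg$ of $SU(N)$, with an error that tends to zero in measure. Here $T(g)$ lists the real and imaginary parts of $\sqrt{2/n}\Tr g^n$, $n\geq1$, and $\cK$ is an explicit infinite matrix built from the subordination functions of $\mu_1\boxtimes\mu_2$. The densities are uniformly integrable, and the two laws are mutually contiguous. In other words, a sequence of events has probability tending to one for the unfolded product if and only if it does for a Haar matrix. No regularity of $\mu_1$ or $\mu_2$, and no rate of convergence to them, is required.

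The law of $C$ is the subject of the multiplicative Horn problem. Its support is described in \cite{AW}, and its density can be written as a character sum \cite{Wit} or as a sum of volumes of polytopes \cite{FT}. For the additive analogue, asymptotics on the exponential scale $N^2$ are studied in \cite{BGH,NS}, the local law is proved in \cite{BES}, and universality of the bulk correlation functions in \cite{CL}. Fluctuations of finitely many traces are described by second order freeness \cite{MSS}. Comparison of an entire eigenvalue distribution with a classical ensemble, through a change of variables, was developed for log-gases in \cite{Shc,BFG} and for perturbative several-matrix models in \cite{FG}. Those arguments start from a formula or a perturbative expansion for the density. To our knowledge, no such comparison was known for the product of two general conjugacy classes.

Contiguity gives access to statistics that involve all the eigenvalues at once. For example, the centered logarithm of the modulus of the characteristic polynomial of $C$ has maximum $\log N-\frac34\log\log N$, up to a tight error (Corollary \ref{cor:FHK}). For Haar matrices this was predicted in \cite{FHK} and proved in \cite{CMN}. For Wigner matrices, the leading order is found in \cite{BLZ}, where tight errors are reached under Gaussian divisibility. In combination with \cite{AWZ}, our conclusions extend to the product of any sufficiently large fixed number of matrices with a common non-degenerate limiting spectrum (Proposition \ref{prop:k}).

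We also obtain a matrix form of the convergence to the Haar measure proved in \cite{AWZ}. For fixed $k\geq3$, the product of $k$ independent uniform conjugates of $g_N\in SU(N)$ tends to the Haar measure in total variation if and only if $N|N^{-1}\Tr g_N|^k\to0$. For $k=2$ one must add the condition $N^{-1}\Tr g_N^2\to0$ (Proposition \ref{prop:mix}). Mixing of conjugacy classes in compact groups is usually studied through character bounds \cite{HJ,AGL,Char}. The bounds of \cite{Char} have the sharp exponent for large traces and yield cutoff. Our criterion covers the shortest products, and parallels the results of \cite{LS,TT} for symmetric groups.

The proof rests on a bound for Fisher information. Integration by parts writes the logarithmic gradient of the density as a conditional expectation given $C$, as in Malliavin calculus and in Voiculescu's liberation theory \cite{V99}. An exact identity, which can be iterated, computes this conditional expectation with error $N^{-1+o(1)}$. It follows that the unfolded density is essentially a function of the traces of a few powers, and these traces are close to Gaussian. Positivity of the density of $\nu$ is used throughout; we do not treat free convolutions whose support has edges.

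Section 2 contains the notation and the facts about subordination that we need. Two averaging estimates are proved in Section 3, and the local limit theorem in Section 4. Section 5 gives the applications.

\section{preliminaries}

\subsection{Matrices and free variables}
The dimension $N$ tends to infinity along some sequence, and all assertions are made for large $N$. We keep the notation $A,B,C,\mu_{j,N},\mu_j,\nu_N,\nu$ of the introduction, and assume that
\begin{equation}\label{H}
\nu\geq c\,d\theta\ \text{ for some }c>0,\qquad \mu_1(\{\zeta\})+\mu_2(\{\zeta'\})<1\quad(\zeta,\zeta'\in\T).\tag{H}
\end{equation}
By the second condition there are an integer $q$ and numbers $p_1+p_2<1$ such that $\mu_j$ and $\mu_{j,N}$ give mass at most $p_j$ to every arc of length $2\pi/q$. Also, neither $\mu_j$ is a point mass, and one of them has at least three points in its support. The letters $c,K$ denote positive constants, independent of $N$, which may change from line to line. We write $\tr=N^{-1}\Tr$, $X^\circ=X-\tr X$ and $\Ad g(X)=gXg^{-1}$. Functions on $\T$ are identified with periodic functions of $\theta$, and a dot means $d/d\theta$.

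A \emph{word} $w$ is a product of $|w|$ letters $A^{\pm1},B^{\pm1}$. A \emph{polynomial} is a deterministic linear combination $x=\sum x_ww$, and $\|x\|_{\ell^1}=\sum|x_w|$. Polynomials are evaluated both on the random matrices and on free unitaries with laws $\mu_{1,N},\mu_{2,N}$, which are again denoted by $A,B$. In the free setting the trace is $\tau$ and the operator norm is $\|\cdot\|_\tau$.

A \emph{reduced product} is an alternating product of centered functions of $A$ and of $B$. Two reduced products are orthogonal in $\cH=L^2(\tau)$ unless they have the same length and begin with functions of the same variable. In that case their inner product is the product of the inner products of their factors. We write $\mathcal W_d$ for the span of $1$ and the reduced products of length at most $d$. It contains all polynomials of degree at most $d$.

We use two known facts about a fixed number of independent Haar matrices. First, a function $F$ of these matrices which is $\lambda$-Lipschitz for the Hilbert--Schmidt norm satisfies
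\begin{equation}\label{conc}
\PP(|F-\E F|>t)\leq Ke^{-cNt^2/\lambda^2};
\end{equation}
see \cite[Theorem 5.17]{Mec}. Second, there is an absolute integer $s\geq1$ such that
\begin{equation}\label{mean}
|\E\tr w-\tau(w)|\leq K|w|^sN^{-2}
\end{equation}
for every word $w$ in independent uniform conjugates of deterministic unitary matrices. This is the expansion of order zero in \cite[Theorem 1.1]{Par}, applied to the real and imaginary parts of $w$. Consequently, for each $p<\infty$,
\begin{equation}\label{tr}
\|\tr w-\tau(w)\|_{L^p}\leq K_p\big(|w|N^{-1}+|w|^sN^{-2}\big).
\end{equation}
Put $Z(\psi)=\Tr\psi(C)-N\int\psi\,d\nu_N$. Expanding $\psi$ in its Fourier series gives
\begin{equation}\label{lin}
\big\|\sup\{|Z(\psi)|:\|\psi\|_{C^{s+2}}\leq1\}\big\|_{L^p}\leq K_p.
\end{equation}

\subsection{Subordination on the closed disc}
For a law $\mu$ on $\T$ and $z$ in the unit disc $\D$, define $\eta_\mu$ and $h_\mu$ by
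\[
\frac1{1-\eta_\mu(z)}=\int\frac{d\mu(\zeta)}{1-z\zeta},\qquad h_\mu(z)=\frac{\eta_\mu(z)}z.
\]
Then
\begin{equation}\label{poisson}
\frac{1-|\eta_\mu(z)|^2}{|1-\eta_\mu(z)|^2}=\int\frac{1-|z|^2}{|1-z\zeta|^2}\,d\mu(\zeta).
\end{equation}
If $\mu$ is not a point mass, $h_\mu$ maps $\D$ into itself, and $h_\mu(0)$ is the mean of $\mu$. It is an automorphism of $\D$ only if $\mu$ is supported by two points.

The objects defined below depend on $N$ through $h_j=h_{\mu_{j,N}}$. We usually omit this index, and we allow $N=\infty$, with $\mu_{j,\infty}=\mu_j$. For $z\in\D$, the map $F_z(w)=zh_2(zh_1(w))$ has a unique fixed point $\omega_1(z)$ in $\D$. This yields analytic functions on $\D$ satisfying
\begin{equation}\label{sub}
\alpha=h_1(\omega_1),\quad \beta=h_2(\omega_2),\quad \omega_1=z\beta,\quad\omega_2=z\alpha,\quad \eta=z\alpha\beta .
\end{equation}
The $\omega_j$ are the usual subordination functions \cite{BB}. We have
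\begin{equation}\label{res}
\tau\big((1-\omega_1A)^{-1}\big)=\frac1{1-\eta},\qquad \tau\big(A(1-\omega_1A)^{-1}\big)=\frac\alpha{1-\eta},
\end{equation}
and similarly for $B$. Hence
\[
a_z=z(A-\alpha)(1-\omega_1A)^{-1},\qquad b_z=(B-\beta)(1-\omega_2B)^{-1}
\]
are centered, both for $\tau$ and for $\tr$. Multiplying out gives a factorization of the type introduced by Haagerup \cite{Haa}:
\begin{equation}\label{fact}
(1-\eta)(1-zC)=(1-\omega_1A)(1-a_zb_z)(1-\omega_2B).
\end{equation}
Inverting it for small $z$ and applying $\tau$ shows that $\eta=\eta_{\nu_N}$.

Define
\[
\kappa(z,w)=\tau(a_za_w)\tau(b_zb_w),\qquad \tilde\kappa(z,w)=\tau(a_za_w^*)\tau(b_zb_w^*).
\]
The element $y_z=a_z/z$ satisfies $y_z+\alpha=A(1+\omega_1y_z)$. Since $A$ is unitary,
\[
\tau(y_zy_w^*)=\frac{1-\alpha(z)\overline{\alpha(w)}}{1-\omega_1(z)\overline{\omega_1(w)}}.
\]
Together with the corresponding formula for $b_z$, this gives
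\begin{equation}\label{ktilde}
1-\tilde\kappa(z,w)=\frac{(1-z\bar w)\big(1-\eta(z)\overline{\eta(w)}\big)}{\big(1-\omega_1(z)\overline{\omega_1(w)}\big)\big(1-\omega_2(z)\overline{\omega_2(w)}\big)}.
\end{equation}

\begin{lemma}\label{lem:sub}
There is $r_0>1$ such that $\alpha,\beta,\omega_1,\omega_2,\eta$ and $\kappa$ extend analytically to $|z|,|w|\leq r_0$, have modulus at most $1-c$ there, and converge there uniformly as $N\to\infty$. For $|z|=1$ we have $\tau(a_za_z^*)\tau(b_zb_z^*)=1$.
\end{lemma}

\begin{proof}
First let $N=\infty$. We begin with an argument in the spirit of \cite{Bel}. The function $|1-\omega_j\zeta|^{-1}$ is at most $K$ outside an arc of length $2\pi/q$. The Cauchy--Schwarz inequality on that arc, with \eqref{poisson} and \eqref{res}, gives
\[
(1-K|1-\eta|)_+^2(1-|\omega_j|^2)\leq p_j(1-|\eta|^2).
\]
As $|\omega_1\omega_2|\leq|\eta|$, we have $1-|\eta|^2\leq\sum_j(1-|\omega_j|^2)$. Summing over $j$ therefore shows that $|1-\eta|\geq c$. Now \eqref{poisson} and \eqref{H} imply $|\eta|\leq1-c$. So at each point of $\D$ one of the $\omega_j$ lies in a fixed compact subset of $\D$. By \eqref{sub}, both $\alpha$ and $\beta$ stay in such a set.

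For $|z|=1$, any limit point of $\omega_1$ at $z$ is thus a fixed point of $F_z$ in $\D$. Since $F_z$ is not an automorphism, this fixed point is unique, and $|F_z'|<1$ there. The implicit function theorem and compactness give the continuation. They also give the assertions for large $N$, because $h_{\mu_{j,N}}\to h_{\mu_j}$ locally uniformly.

The last assertion follows from \eqref{ktilde}. It implies $|\kappa|\leq1$ on $\T^2$. Equality for $N=\infty$ would make $a_z$ proportional to $a_w^*$, and $b_z$ proportional to $b_w^*$. In each pair, one element is a M\"obius function with its pole outside $\overline\D$, and the other is a M\"obius function with its pole in $\D$. Such functions cannot be proportional on three points. Hence $|\kappa|<1$ on $\T^2$, and the maximum principle finishes the proof after decreasing $r_0$.
\end{proof}

In particular, the moments $m_j=\tau(C^j)$ are $O(r_0^{-|j|})$. The density $\rho(\zeta)=\sum_jm_{-j}\zeta^j$ of $\nu_N$ relative to $d\theta/2\pi$ is analytic, bounded and bounded away from zero in a fixed annulus around $\T$.

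\begin{lemma}\label{lem:decay}
For every word $w$ and every $n\in\mathbb Z$, $|\tau(C^nw)|\leq K^{|w|+1}r_0^{-|n|}$.
\end{lemma}

\begin{proof}
By \eqref{fact}, for small $z$,
\[
\sum_{n\geq0}z^n\tau(C^nw)=(1-\eta)\sum_{j\geq0}\tau\big((1-\omega_1A)^{-1}w(1-\omega_2B)^{-1}(a_zb_z)^j\big).
\]
The terms with $2j>|w|+2$ vanish by orthogonality. The right side is therefore analytic and bounded by $K^{|w|+1}$ for $|z|\leq r_0$. Use Cauchy's estimates, and take adjoints for $n<0$.
\end{proof}

It follows that the $\tau$-conditional expectation of a polynomial $x$ onto $W^*(C)$ is $\langle x\rangle(C)$, where $\langle x\rangle$ is the analytic function
\begin{equation}\label{cond}
\langle x\rangle(\zeta)=\rho(\zeta)^{-1}\sum_{j\in\mathbb Z}\tau(C^jx)\zeta^{-j}.
\end{equation}

\subsection{Unfolding and the limiting covariance}
Let $\varphi(\theta)=\theta+\psi_0(\theta)$ be the primitive of $\rho$ for which $\int\psi_0\,d\nu_N=0$. Then $e^{i\varphi}$ carries $\nu_N$ to the uniform law. The \emph{unfolding map} of $SU(N)$ is
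\[
\Phi_N(g)=g\exp\big(i\psi_0(g)-i\tr\psi_0(g)\big).
\]
On the maximal torus, with coordinates $\theta_1,\dots,\theta_N$, its differential is the compression of $\operatorname{diag}(\rho(\theta_j))$ to the vectors with sum zero. This differential and its inverse are uniformly bounded. Being homotopic to the identity, $\Phi_N$ is a diffeomorphism of the torus. By Weyl's integration formula, $\Phi_N$ carries $J_N\,dg$ to $dg$, where
\begin{equation}\label{jac}
J_N(g)=\tr\big(\rho(g)^{-1}\big)\exp\sum_{j,l=1}^N\Theta(\theta_j,\theta_l),\qquad
\Theta(\theta,\theta')=\log\bigg|\frac{e^{i\varphi(\theta)}-e^{i\varphi(\theta')}}{e^{i\theta}-e^{i\theta'}}\bigg|.
\end{equation}
The kernel $\Theta$ is real-analytic, uniformly in $N$. The uniform law has zero logarithmic potential on $\T$, so
\begin{equation}\label{pot}
\int\Theta(\theta,\cdot)\,d\nu_N=-\int\log|e^{i\theta}-\zeta|\,d\nu_N(\zeta)=\sum_{n\geq1}\frac{\Re(m_{-n}e^{in\theta})}n.
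\end{equation}

Put $e_{2n-1}(\theta)=\sqrt{2/n}\cos n\theta$, $e_{2n}(\theta)=\sqrt{2/n}\sin n\theta$, and $T_k(g)=\Tr e_k(g)$. Define a real symmetric matrix $\cK_N$ by
\begin{equation}\label{cov}
(I+\cK_N)_{kl}=\frac1{2\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\log\bigg|\frac{1-\kappa(e^{-i\theta},e^{-i\theta'})}{1-\tilde\kappa(e^{-i\theta},e^{-i\theta'})}\bigg|\,de_k(\varphi(\theta))\,de_l(\varphi(\theta')).
\end{equation}
By \eqref{ktilde} and Lemma \ref{lem:sub}, the logarithm is the sum of $-\log|e^{i\varphi(\theta)}-e^{i\varphi(\theta')}|$ and a uniformly real-analytic kernel. The first summand contributes $\delta_{kl}$. Hence
\begin{equation}\label{Kdecay}
|(\cK_N)_{kl}|\leq Ke^{-c(k+l)},
\end{equation}
and $\cK_N$ converges in Hilbert--Schmidt norm to $\cK=\cK_\infty$.

For example, let $\mu_1$ and $\mu_2$ have mean zero. Then, for $N=\infty$, we have $\alpha=\beta=0$ and $\kappa(z,w)=c_0zw$, where $c_0=\int\zeta^2d\mu_1\int\zeta^2d\mu_2$. In this case the eigenvalues of $\cK$ are $\pm|c_0|^n$, $n\geq1$.

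\section{averaging estimates}

\subsection{Averaging over the powers of $C$}
We first show that the ergodic averages of a polynomial under $\Ad C$ approach $W^*(C)$ in operator norm. This is an analogue of the averaging argument of Powers \cite{Pow}. It will be important that the bound is polynomial in the degree.

\begin{prop}\label{prop:avg}
Let $x$ be a polynomial of degree at most $d$, where $d\geq1$, and let $L\geq1$. There is a bounded Borel function $F$ such that
\[
\bigg\|\frac1L\sum_{n=0}^{L-1}C^nxC^{-n}-F(C)\bigg\|_\tau\leq Kd^2L^{-1/6}\|x\|_\tau .
\]
\end{prop}

\begin{proof}
We work with the left action on $\cH$ and assume $\|x\|_\tau\leq1$. Fix $z\in\T$ and $0<\delta<1/2$, and put $x'=x-\langle x\rangle(\bar z)$. The main point is that every unit vector $v$ with $\|(1-zC)v\|\leq\delta^2$ satisfies
\begin{equation}\label{flat}
|\langle x'v,v\rangle|\leq Kd^2\delta\log(1/\delta).
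\end{equation}

Write $S=a_zb_z=ab$, where $a,b$ are positive multiples of $a_z,b_z$ with $L^2$ norm one. Let $\cH_-$ be the closed span of the reduced products beginning with a function of $B$. Let $\cH_+=\cH_-^\perp$, and let $P_\pm$ be the corresponding projections. Then $S$ maps $\cH_+$ isometrically into itself, and $S^*$ does the same for $\cH_-$. The operators $D_+=1-\omega_2B$ and $D_-=1-\bar\omega_1A^*$ are bounded and have bounded inverses. By \eqref{fact} and its adjoint, the norms of
\begin{equation}\label{three}
(1-zC)v,\qquad (1-S)D_+v,\qquad (1-S^*)D_-v
\end{equation}
are comparable for every vector $v$.

Let $v$ be as in \eqref{flat}, and let $\approx$ denote equality up to a vector of norm $O(\delta)$. Put $u=P_-D_+v$. Since $(1-S^*)u\in\cH_-$,
\[
\|(1-S^*)u\|^2=2\Re\langle u,(1-S^*)u\rangle=2\Re\langle(1-S)D_+v,u\rangle=O(\delta^2).
\]
By \eqref{three}, the vector $v'=D_-^{-1}u$ satisfies $zBv'\approx A^*v'$. For a function $y$ of $A$ we have $P_-yP_-=\tau(y)P_-$. Thus \eqref{res} gives
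\[
P_-D_+v'\approx P_-(1-\alpha A^*)D_-^{-1}u=\lambda u,\qquad \lambda=\frac{1-|\alpha|^2}{1-\bar\eta},\quad|\lambda|\geq c.
\]
Set $u_-=u/\lambda$ and $u_+=P_+D_+(v-D_-^{-1}u_-)$. These vectors have bounded norms, $u_\pm\in\cH_\pm$, and
\begin{equation}\label{split}
v\approx D_+^{-1}u_++D_-^{-1}u_-,\qquad Su_+\approx u_+,\qquad S^*u_-\approx u_- .
\end{equation}

Let $m=d+2$, and let $y\in\mathcal W_m$ have bounded operator norm. We can write $yS^m=\sum_{l=m}^{3m}y_l$, where $y_l$ is a combination of reduced products of length $l$ ending in $b$. The $y_l$ are orthogonal, so their $L^2$ norms are at most $\|y\|_\tau$. For $n\geq2m$, the rule for inner products of reduced products gives
\[
\langle yS^nu_+,S^nu_+\rangle=\sum_j\langle y_{2j},S^j\rangle\langle S^{n-m}u_+,S^{n-j}u_+\rangle .
\]
Since $\|S^ju_+-u_+\|\leq Kj\delta$, the choice $n=2m$ yields
\begin{equation}\label{diag}
\langle yu_+,u_+\rangle=\gamma_+(y)\|u_+\|^2+O(d^2\delta),\qquad \gamma_+(y)=\sum_j\langle y_{2j},S^j\rangle.
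\end{equation}
The same argument with $S^*$ gives the corresponding formula for $u_-$, with a constant $\gamma_-(y)$.

In the mixed inner product $\langle yS^nu_+,S^{*n}u_-\rangle$ only odd $l$ contribute. In each of these terms, the first $l$ factors are followed by at least $n-2m$ pairs $ab$ on the left and pairs $a^*b^*$ on the right. Each such pair contributes $\tau(a^2)\tau(b^2)=\kappa(z,z)$. Taking $n=2m+\lceil K\log(1/\delta)\rceil$, we obtain
\begin{equation}\label{mixed}
|\langle yu_+,u_-\rangle|\leq Kn\delta+Kd\,|\kappa(z,z)|^{n-2m}\leq Kd\,\delta\log(1/\delta).
\end{equation}

In view of \eqref{split}--\eqref{mixed}, the estimate \eqref{flat} will follow if the constants $\gamma_\pm\big((D_\pm^{-1})^*x'D_\pm^{-1}\big)$ vanish. For $t<1$ let $v_t$ be the vector $(1-tzC)^{-1}$, normalized in $\cH$. Before normalization its norm tends to infinity as $t\uparrow1$. Hence $(1-zC)v_t\to0$ and $(1-zC)v_t^*\to0$. Also
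\[
\langle x'v_t,v_t\rangle=\langle x'v_t^*,v_t^*\rangle=\int\langle x'\rangle|v_t|^2\,d\nu_N\longrightarrow\langle x'\rangle(\bar z)=0 .
\]
The operator $(1-a_wb_w)^{-1}$ preserves $\cH_+$ for small $w$, and so for all $w\in\D$ by analyticity. By \eqref{fact} at $w=tz$, the vector $D_+v_t$ is within $o(1)$ of $\cH_+$. Likewise $D_-v_t^*$ is within $o(1)$ of $\mathbb C1\oplus\cH_-$, and its scalar component tends to zero because $v_t^*\to0$ weakly. By \eqref{three}, we may apply \eqref{diag} and its analogue to $P_+D_+v_t$ and $P_-D_-v_t^*$, with $\delta\to0$. The norms of these vectors are bounded below, so both constants vanish. This proves \eqref{flat}.

We may assume that $L$ is large. Take $\delta=L^{-1/5}$, and divide $\T$ into $n=\lceil4\pi\delta^{-2}\rceil$ equal arcs, with spectral projections $P_1,\dots,P_n$ for $C$. Denote the average in the statement by $\bar x$. Apply \eqref{flat} on unions of two adjacent arcs. It shows that $P_i\bar xP_i$ is a multiple of $P_i$, and that $P_i\bar xP_{i\pm1}=0$, up to errors $Kd^2\delta\log(1/\delta)$.

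If arcs $i$ and $j$ are distinct and not adjacent, let $\zeta_i$ be the midpoint of arc $i$. The block $Y=P_i\bar xP_j$ satisfies
\[
cn^{-1}\|Y\|_\tau\leq\|Y(C-\zeta_i)\|_\tau-\|(C-\zeta_i)Y\|_\tau\leq\|[C,\bar x]\|_\tau\leq2/L.
\]
These blocks lie on fewer than $n$ cyclic diagonals, so their sum has norm at most $Kn^2/L\leq KL^{-1/5}$. The proposition follows.
\end{proof}

A small norm in the free setting passes to the matrices, at the cost of a smaller exponent.

\begin{lemma}\label{lem:norm}
Fix $0<\gamma\leq1$ and $p<\infty$. Let $y$ be a polynomial of degree at most $N^{1/(4s)}$, with $\|y\|_{\ell^1}\leq1$ and $\|y\|_\tau\leq N^{-\gamma}$. Then the operator norm of the random matrix $y$ satisfies $(\E\|y\|^p)^{1/p}\leq2N^{-\gamma/8}$.
\end{lemma}

\begin{proof}
Let $n=\lceil1/\gamma\rceil$. By \eqref{mean},
\[
\E\|y\|^{2n}\leq N\,\E\tr(y^*y)^n\leq N^{-1}+K(2n)^sN^{-3/4}\leq N^{-1/2}.
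\]
Thus $\E\|y\|\leq N^{-\gamma/8}$. The function $\|y\|$ is $KN^{1/4}$-Lipschitz, and \eqref{conc} applies.
\end{proof}

\subsection{A spectral gap}
Consider the random operator $\cM=\frac13(1+\Ad A+\Ad C)$ on $M_N(\mathbb C)$. Write $\|\cM\|_0$ for its norm on the traceless matrices, equipped with the Hilbert--Schmidt norm.

\begin{prop}\label{prop:gap}
There is $t_0<1$ such that $\PP(\|\cM\|_0>t_0)\leq e^{-cN}$.
\end{prop}

\begin{proof}
Matrix norms in this proof are Hilbert--Schmidt norms, unless stated otherwise. Suppose that $\|\cM\|_0>1-\varepsilon$. Then some traceless Hermitian $X$ of norm one satisfies $\|[A,X]\|+\|[B,X]\|\leq K\sqrt\varepsilon$. Subtract a median eigenvalue from $X$, and take the positive or negative part. This does not increase the commutators, and produces $Y\geq0$ of rank at most $N/2$ with $\|Y\|\geq1/2$.

We use level sets, as in \cite{Con}. In an eigenbasis of $Y$,
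\[
\int_0^\infty\|[A,1_{\{Y^2>t\}}]\|^2dt=\sum_{i,j}|A_{ij}|^2|y_i^2-y_j^2|\leq2\|[A,Y]\|\,\|Y\|.
\]
The same holds for $B$, while the ranks of these projections integrate to $\|Y\|^2$. So there is a projection $Q$ of rank $1\leq r\leq N/2$ with
\[
\|[A,Q]\|^2+\|[B,Q]\|^2\leq K\sqrt\varepsilon\,r.
\]

A partition of $\T$ into $q$ equal arcs splits $\mathbb C^N$ into spectral subspaces of $A$, of dimensions $n_l\leq p_1N$. A uniformly rotated partition separates $\zeta$ from $\zeta'$ with probability at most $Kq|\zeta-\zeta'|$. Hence, for some such partition, the off-diagonal blocks of $Q$ have total squared norm at most $Kq\sqrt r\,\|[A,Q]\|$. A projection of rank $r$ nearest to a block diagonal Hermitian matrix can be chosen block diagonal. Given $\delta>0$, it follows for small $\varepsilon$ that $Q$ is within $\delta\sqrt r$ of a block diagonal projection of rank $r$. There are at most $(N+1)^{q+1}$ choices for the blocks and for the ranks $r_l$ in them. By concavity of $t(1-t)$,
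\[
\sum_lr_l(n_l-r_l)\leq p_1N\sum_lr_l(1-r_l/n_l)\leq p_1r(N-r).
\]

We recall two estimates of Szarek \cite{Sza}. The projections of rank $r$ in $\mathbb C^n$ have a $\delta$-net for the operator norm with at most $(K/\delta)^{2r(n-r)}$ elements. For $r\leq N/2$, a Hilbert--Schmidt ball of radius $\delta\sqrt r$ among the projections of rank $r$ in $\mathbb C^N$ has invariant measure at most $(K\delta)^{2r(N-r)}$.

By the first estimate, $Q$ is within $3\delta\sqrt r$ of a set of at most $(N+1)^{q+1}(K/\delta)^{2p_1r(N-r)}$ projections attached to $A$. It is equally close to a similar set attached to $B$. These are deterministic sets conjugated by independent Haar matrices. By the second estimate and a union bound,
\[
\PP(\|\cM\|_0>1-\varepsilon)\leq(N+1)^{2q+2}\sum_{1\leq r\leq N/2}\big(K\delta^{1-p_1-p_2}\big)^{2r(N-r)}.
\]
Choose first $\delta$ and then $\varepsilon$ small.
\end{proof}

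\section{Fisher information and the local limit theorem}

\subsection{A bound for Fisher information}
Fix $t_1\in(t_0,1)$. Let $\chi\in[0,1]$ be a fixed Lipschitz function of $\|\cM\|_0$, equal to $1$ on $[0,t_0]$ and to $0$ on $[t_1,1]$. The probability measure $\widehat\PP=\chi^2\PP/\E\chi^2$ is invariant under simultaneous conjugation of $A$ and $B$. It is at most $2\PP$, and it is exponentially close to $\PP$ in total variation. We write $\hE$ for its expectation.

For a skew-Hermitian $X$, let $\nabla_X^A$ be the derivative along $(e^{tX}Ae^{-tX},B)$ at $t=0$, and define $\nabla^B_X$ similarly. Extend both complex-linearly in $X$, and set $\nabla_X=\frac13(2\nabla_X^A+\nabla_X^B)$. For a matrix-valued function $W$ of $(A,B)$, let $\dv W$ be the trace of the linear map $X\mapsto\nabla_XW$. Define $\dv^A$ and $\dv^B$ in the same way. All three divergences have $\PP$-expectation zero. They are computed by the rule that $X\mapsto uXv$ has trace $\Tr u\Tr v$.

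Direct calculation gives $\nabla_XC=(X-\cM X)C$. On the support of $\chi$ put
\[
\mathcal GX=\sum_{n\geq0}\cM^nX^\circ,\qquad \Lambda_X=\nabla_{\mathcal GX},\qquad\text{so that}\qquad\Lambda_XC=X^\circ C.
\]
Let $\Dv W$ be the trace of $X\mapsto\Lambda_XW$. Define a random matrix $\Xi$ by requiring $N\Tr(\Xi X)=\chi^{-2}\dv(\chi^2\mathcal GX)$ for every constant $X$. The identity $\E\dv(\chi^2\mathcal GW)=0$ then reads
\begin{equation}\label{ibp}
\hE\big[\Dv W+N\Tr(\Xi W)\big]=0 .
\end{equation}
Take $W=F(C)X$, with $F$ scalar and $X\in\mathfrak{su}(N)$ constant. We see that under $\widehat\PP$ the matrix $C$ has a density $\hat f$ of finite Fisher information. Its logarithmic derivative along $t\mapsto e^{tX}C$ is
\begin{equation}\label{score}
\partial_X\log\hat f(C)=N\Tr\big(\hE[\Xi\mid C]X\big).
\end{equation}

The following identity is the key step. Given a polynomial $x$, write the linear map $X\mapsto\Lambda_Xx$ as $\sum_iu_iXv_i$ with matrices $u_i,v_i$. The matrix
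\[
\mathcal R_n(x)=\sum_i\tr(C^nu_i)\,C^{-n}v_i
\]
does not depend on the choice of this representation.

\begin{lemma}\label{lem:id}
For every polynomial $x$ and every $n\geq1$, the matrix
\begin{multline*}
\sum_{|j|\leq n}\big(\tr(C^jx)C^{-j}-\tr(C^{-j})C^jx\big)+\mathcal R_{-n}(x)-\mathcal R_{n+1}(x)\\
+\big(C^n\Xi C^{-n}-C^{-n-1}\Xi C^{n+1}\big)x
\end{multline*}
has conditional expectation zero given $C$, under $\widehat\PP$.
\end{lemma}

\begin{proof}
The conditional expectation is a conjugation-equivariant function of $C$. It therefore suffices to test against smooth equivariant matrix functions $H=H(C)$. Apply \eqref{ibp} to
\[
W=\Ad C^{-n}(xH)-\Ad C^{n+1}(xH)=(1-\Ad C)\sum_{|j|\leq n}\Ad C^j(xH).
\]
The term $N\Tr(\Xi W)$ equals
\[
N^2\tr\big((C^n\Xi C^{-n}-C^{-n-1}\Xi C^{n+1})xH\big).
\]
In $\Dv W$, differentiating $x$ gives $N^2\tr((\mathcal R_{-n}(x)-\mathcal R_{n+1}(x))H)$.

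Next put
\[
\vartheta_j=\Tr C^j\Tr(C^{-j}xH)-\Tr C^{-j}\Tr(C^jxH).
\]
Differentiating the powers of $C$ in $\Ad C^{n+1}$ gives $\sum_{j=0}^n\vartheta_j$. Doing so in $\Ad C^{-n}$ gives $-\sum_{j=-n}^{-1}\vartheta_j$. Since $\vartheta_{-j}=-\vartheta_j$, these contributions cancel in $\Dv W$.

Finally we differentiate $H$. By cyclicity of the trace, the factor $1-\Ad C$ may be applied to $X$ instead. Now $\Lambda_{X-CXC^{-1}}C=[X,C]$, so equivariance gives $\Lambda_{X-CXC^{-1}}H=[X,H]$. The contribution is thus the trace of $X\mapsto\sum_{|j|\leq n}C^jx[X,H]C^{-j}$, which is
\[
\sum_{|j|\leq n}\big(\Tr(C^jx)\Tr(C^{-j}H)-\Tr(C^{-j})\Tr(C^jxH)\big).
\]
Add the contributions and divide by $N^2$.
\end{proof}

Let $\tilde f=(\hat f/J_N)\circ\Phi_N^{-1}$ be the density of $\Phi_N(C)$ under $\widehat\PP$. Gradients on $SU(N)$ refer to the Hilbert--Schmidt metric.

\begin{thm}\label{thm:fisher}
We have $\int|\nabla\tilde f^{1/2}|^2\,dg\leq N^{1+o(1)}$.
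\end{thm}

\begin{proof}
Fix $0<\varepsilon<1/(8s)$. In this proof the constants $K$ may depend on $\varepsilon$. Call a polynomial \emph{admissible} if its degree is at most $KN^\varepsilon$ and its $\ell^1$ norm is at most $\log^KN$. Write $Y\simeq Y'$ if
\[
(\hE\tr|Y-Y'|^2)^{1/2}\leq KN^{3\varepsilon-1}.
\]
On the support of $\chi$, the terms with $n>\log^2N$ in the series for $\mathcal G$, and in its derivative, add up to less than any power of $N^{-1}$. We may discard them. The part of $\Xi$ in which $\chi$ is differentiated is exponentially small in $L^2(\widehat\PP)$, by Proposition \ref{prop:gap}.

We first replace $\Xi$ by a polynomial. The operator $\cM^n$ is an average of operators $\Ad w$, over words with $|w|\leq2n$. We have $(\nabla_Xw)w^{-1}=\sum_uc_u\,uXu^{-1}$, where $u$ runs over the initial segments of $w$ and $\sum|c_u|\leq2|w|$. For constant $X$, it follows that
\[
\dv(wXw^{-1})=N\Tr\Big(X\sum_uc_u\,w^{-1}\big(\tr(u)u^{-1}-\tr(u^{-1})u\big)w\Big).
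\]
Replace $\tr(u^{\pm1})$ by $\tau(u^{\pm1})$ and use \eqref{tr}. This gives $\Xi\simeq\xi$, where the polynomial $\xi$ has degree and $\ell^1$ norm at most $\log^KN$. The error here is in fact at most $N^{-1}\log^KN$.

Let $x$ be admissible. After the truncation of $\mathcal G$, we have $\Lambda_Xx=\sum_ic_iu_iXv_i$, where $u_i,v_i$ are words of length at most $KN^\varepsilon$ and $\sum|c_i|\leq\log^KN$. By Lemma \ref{lem:decay} there is $n_0\leq KN^\varepsilon$ such that the sums over $|j|\geq n_0$ of $|\tau(C^ju_i)|$, of $|\tau(C^jx)|$ and of $|m_j|$ are all at most $N^{-2}$. Put $L=\lceil N^\varepsilon\rceil$. For $n_0\leq n<n_0+L$, replace the normalized traces in Lemma \ref{lem:id} by their free values. By \eqref{tr}, the total error is at most $N^{2\varepsilon-1}\log^KN$. The terms $\mathcal R$ become negligible, and \eqref{cond} gives
\[
\rho(C)\,\hE[x\mid C]\simeq\rho(C)\langle x\rangle(C)+\hE\big[(C^n\xi C^{-n}-C^{-n-1}\xi C^{n+1})x\,\big|\,C\big].
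\]
Let $R$ be the Fourier series of $1/\rho$, truncated at degree $\log^2N$. Multiply by $R(C)$ and average over $n$. The result is
\begin{equation}\label{step}
\hE[x\mid C]\simeq\langle x\rangle(C)+\hE[yx\mid C],
\end{equation}
where $y$ is the admissible polynomial
\[
y=R(C)\,\frac1L\sum_{n=n_0}^{n_0+L-1}\big(C^n\xi C^{-n}-C^{-n-1}\xi C^{n+1}\big).
\]

Each of the two averages in $y$ is conjugate to $L^{-1}\sum_{n=0}^{L-1}C^n\xi C^{-n}$ by a power of $C$. The function $F(C)$ of Proposition \ref{prop:avg} therefore cancels, and $\|y\|_\tau\leq N^{-\varepsilon/7}$. Apply Lemma \ref{lem:norm} to $y/\log^KN$. It shows that $(\hE\|y\|^p)^{1/p}\leq N^{-\varepsilon/60}$ for every fixed $p$.

Since $yx$ is again admissible, we can iterate \eqref{step}. Start with $x_0=\xi$, let $x_{i+1}=y_ix_i$, and stop after $i_0=\lceil61/\varepsilon\rceil$ steps. H\"older's inequality gives $x_{i_0}\simeq0$. Hence
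\begin{equation}\label{v}
\hE[\Xi\mid C]\simeq v(C),\qquad v=\langle x_0+\dots+x_{i_0-1}\rangle .
\end{equation}

We now identify the deterministic function $v$. By Lemma \ref{lem:decay}, the Fourier coefficients of $v$ and of $\rho v$ are at most $\log^KN$, and are at most $e^{-c|j|}$ for $|j|>KN^\varepsilon$. For $j\geq0$,
\[
\Dv C^j=\sum_{l=0}^{j-1}\Tr C^l\Tr C^{j-l}-j\tr C^j,\qquad \Dv C^{-j}=-\overline{\Dv C^j}.
\]
Thus \eqref{ibp}, \eqref{v} and \eqref{tr} give, for $0\leq j\leq KN^\varepsilon$,
\[
\int\zeta^jv\,d\nu_N=-\sum_{l=0}^{j-1}m_lm_{j-l}+O(N^{3\varepsilon-1}).
\]
For $\zeta^{-j}$ the main term is replaced by its negative conjugate. Let
\[
v_0=P-\bar P,\qquad P(\zeta)=\sum_{l\geq1}m_{-l}\zeta^l.
\]
Since $\rho v_0=P+P^2-\bar P-\bar P^2$, the function $v_0$ satisfies these relations exactly. Consequently $\sup|v-v_0|\leq KN^{4\varepsilon-1}$.

On the other hand, \eqref{jac}, \eqref{pot} and \eqref{lin} show that
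\[
\partial_{\theta_l}\log J_N(C)=2\sum_j\partial_1\Theta(\theta_l,\theta_j)+O(N^{-1})=iNv_0(e^{i\theta_l})+O(1),
\]
where the maximum over $l$ of the last error is bounded in $L^2$. Comparing with \eqref{score}, we obtain
\[
\hE\,|\nabla\log(\hat f/J_N)(C)|^2\leq KN^3\cdot N^{8\varepsilon-2}=KN^{1+8\varepsilon}.
\]
The gradient of a class function is its gradient on the maximal torus, where the differential of $\Phi_N^{-1}$ is bounded. As $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Linear statistics}
We need a Gaussian approximation for a growing number of traces. It will come from the following approximate Stein identity, in which the covariance is that of second order freeness \cite{MSS}. Put $T_k'=Z(e_k\circ\varphi)$.

\begin{lemma}\label{lem:stein}
Let $\log^2N\leq M\leq N$, $T'=(T'_1,\dots,T'_{2M})$ and $F\in C^1(\mathbb R^{2M})$. For $k\leq2M$,
\begin{multline*}
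\Big|\E[T_k'F(T')]-\sum_{l\leq2M}(I+\cK_N)_{kl}\,\E\,\partial_lF(T')\Big|\\
\leq\frac{M^K}N\Big(\|F(T')\|_{L^2}+\sum_{l\leq 2M}\|\partial_lF(T')\|_{L^2}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $\mathcal L(z)=-\sum_{n\geq1}z^nZ(\zeta^n)/n$. Take logarithms of determinants in \eqref{fact}, once for $\tr$ and once for $\tau$, and subtract. This gives $\mathcal L(z)=\Tr\log(1-a_zb_z)$ near the origin. Thus, throughout $\D$,
\[
\mathcal L'(z)=-\Tr X_z,\qquad X_z=V_z(a_z'b_z+a_zb_z'),\qquad V_z=(1-a_zb_z)^{-1}.
\]
Here primes are derivatives in $z$, and $a_z',b_z'$ are centered.

Let $|z|=|w|=1-M^{-2}$. By \eqref{fact}, each matrix whose trace is taken below is a series $\sum x_uu$ in words, with $\sum|x_u|(1+|u|)^s\leq M^K$. By \eqref{tr}, its normalized trace differs from its free trace by $O(M^K/N)$ in $L^4$.

Suppressing $z$, and using $\Tr b=\Tr b'=0$, we compute
\[
\dv^BX=\Tr(Va)\Tr(bX)-\Tr(Vab)\Tr X-N\Tr X.
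\]
For small $z$, the elements $Va$, $bX$, $Vab$ and $X$ are sums of reduced products. So their free traces vanish for all $z\in\D$. Therefore
\[
\mathcal L'(z)=N^{-1}\dv^BX_z+O(M^K/N)\quad\text{in }L^2.
\]
Furthermore,
\[
-N^{-1}\nabla^B_{X_z}\mathcal L(w)=\tr\big(X_z(b_wV_wa_w-V_wa_wb_w)\big).
\]
Expansion into reduced products shows that the corresponding free trace is
\[
\sum_{n\geq1}\kappa^{n-1}\partial_z\kappa=-\partial_z\log(1-\kappa(z,w)).
\]
The same holds with $\overline{\mathcal L(w)}$, $a_w^*$, $b_w^*$, $\tilde\kappa$ in place of $\mathcal L(w)$, $a_w$, $b_w$, $\kappa$.

We extract Taylor coefficients by Cauchy's formula, and take complex conjugates to reach negative indices. For $0<|j|,|l|\leq M^2$ this gives matrix functions $W_j$ such that, in $L^2$,
\begin{align*}
Z(\zeta^j)&=N^{-1}\dv^BW_j+O(M^K/N),\\
-N^{-1}\nabla^B_{W_j}Z(\zeta^l)&=\sigma_{j,l}+O(M^K/N).
\end{align*}
Here $\sigma_{-j,-l}=\overline{\sigma_{j,l}}$, and
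\[
\sum_{j,l\geq1}\frac{\sigma_{j,l}z^jw^l}{jl}=-\log(1-\kappa),\qquad
\sum_{j,l\geq1}\frac{\sigma_{j,-l}z^j\bar w^l}{jl}=-\log(1-\tilde\kappa).
\]
By Parseval's formula, the value of the bilinear form $\sigma$ on the Fourier coefficients of $e_k\circ\varphi$ and $e_l\circ\varphi$ is the integral \eqref{cov}. For $k\leq2M$, the $j$th coefficient of $e_k\circ\varphi$ is $O(e^{KM-c|j|})$, so the frequencies beyond $M^2$ are negligible. The lemma now follows from $\E\dv^B(F(T')W_j)=0$.
\end{proof}

\begin{lemma}\label{lem:pos}
We have $I+\cK\geq cI$ on $\ell^2$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:stein}, with $F$ linear, gives $\E T_k'T_l'\to(I+\cK)_{kl}$. So $I+\cK\geq0$. Since $\cK$ is compact, it remains to exclude a nonzero real vector $t$ with $t=-\cK t$. Such a vector decays exponentially, by \eqref{Kdecay}. The functions $\psi=\sum t_ke_k\circ\varphi$ are then uniformly analytic, and \eqref{lin} gives $\E Z(\psi)^2\to0$.

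Let $W=\dot\psi(C)-A^*\dot\psi(C)A$. Then $\nabla^A_WZ(\psi)=-i\|W\|_{\HS}^2$. On the event $\|\cM\|_0\leq t_0$,
\[
\|W\|_{\HS}=3\|(1-\cM)\dot\psi(C)\|_{\HS}\geq c\|\dot\psi(C)^\circ\|_{\HS}.
\]
The limit of $\dot\psi$ is not constant, so $\E\|W\|_{\HS}^2\geq cN$. On the other hand, $N^{-2}\dv^AW$ is a rapidly convergent sum of products of two normalized traces. It has mean zero, so \eqref{tr} gives $\|\dv^AW\|_{L^2}\leq KN$. Thus
\[
cN\leq|\E[Z(\psi)\dv^AW]|=o(N),
\]
which is a contradiction.
\end{proof}

\subsection{The local limit theorem}
Let $\gamma$ be the law of a sequence of independent standard real Gaussian variables. By \eqref{Kdecay} and Lemma \ref{lem:pos}, the centered Gaussian law with covariance $I+\cK$ is equivalent to $\gamma$. Its density is
\[
\cD(t)=\det(I+\cK)^{-1/2}\exp\Big(\tfrac12\big\langle\cK(I+\cK)^{-1}t,t\big\rangle\Big).
\]
The matrix $\cK(I+\cK)^{-1}=\cK-\cK(I+\cK)^{-1}\cK$ also satisfies \eqref{Kdecay}. So $\cD$ can be evaluated at the bounded sequence $T(g)=(T_k(g))_{k\geq1}$.

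Recall that two sequences of laws are \emph{mutually contiguous} if the same sequences of events have probability tending to zero under both. We come to the main result.

\begin{thm}\label{thm:main}
Assume \eqref{H}. For large $N$, the unfolded product $\Phi_N(AB)$ has a density $f_N$ relative to the Haar measure of $SU(N)$. As $N\to\infty$, the following hold.
\begin{enumerate}[$(1)$]
\item The functions $f_N$ are uniformly integrable, and $f_N-\cD(T)\to0$ in Haar measure.
\item The law of $\Phi_N(AB)$ and the Haar measure are mutually contiguous.
\item $\int|f_N-1|\,dg\to\int|\cD-1|\,d\gamma$.
\end{enumerate}
\end{thm}

\begin{proof}
Multiplication is a real-analytic map on the product of the two conjugacy classes, which is connected. It is a submersion wherever $\|\cM\|_0<1$, and hence almost everywhere. So $f_N$ exists. It is exponentially close to $\tilde f$ in $L^1$, and we may work with $\tilde f$.

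Put $M=\lfloor N^\delta\rfloor$, where $\delta>0$ is small. The exponents $K$ below do not depend on $\delta$. Let $\pi$ and $\pi_0$ be the laws of $\mathbf T=(T_1,\dots,T_{2M})$ under $\tilde f\,dg$ and under $dg$. We write $\|\cdot\|$ for the total variation norm.

We first show that $\tilde f$ is nearly a function of $\mathbf T$. Represent a highest weight by a decreasing vector $\lambda\in\mathbb Z^N$ with $\lambda_{\lceil N/2\rceil}=0$, and put $|\lambda|=\sum|\lambda_i|$. The eigenvalue of $-\Delta$ on its character is at least
\[
\sum_{i<j}(\lambda_i-\lambda_j)\geq N|\lambda|/2.
\]
This character is a symmetric Laurent polynomial whose exponent vectors have $\ell^1$ norm at most $|\lambda|$. It is therefore a polynomial in the traces $\Tr g^{\pm n}$ with $n\leq|\lambda|$. By Theorem \ref{thm:fisher}, the characters with $|\lambda|>M$ contribute at most $N^{o(1)}/M$ to the squared $L^2$ norm of $\tilde f^{1/2}$. Thus $\tilde f$ is within $o(1)$ in $L^1$ of a function of $\mathbf T$. Taking conditional expectations, we get
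\begin{equation}\label{suff}
\int\Big|\tilde f-\frac{d\pi}{d\pi_0}(\mathbf T)\Big|\,dg\to0 .
\end{equation}

Next we show that $\pi$ and $\pi_0$ are insensitive to small translations. Let $Y(g)=\sum_{n=1}^{2M}|\Tr g^n|^2$. For some constant $K_1$, its expectation under either law is at most $M^{K_1}$. For $\tilde f\,dg$ this follows from \eqref{lin}, since $|\Tr\Phi_N(C)^n|=|Z(e^{in\varphi})|$. For $dg$ it follows from \eqref{conc}, since these traces have mean zero. Put $n_k=\lceil k/2\rceil$. For $k,l\leq2M$ we have
\begin{equation}\label{gamma}
\begin{split}
\Gamma_{kl}:=N^{-1}\nabla T_k\cdot\nabla T_l&=n_k\delta_{kl}+O\big(M^K(1+Y)/N\big),\\
N^{-1}\Delta T_k&=-n_kT_k+O\big(M^K(1+Y)/N\big).
\end{split}
\end{equation}
Indeed, $\Gamma_{kl}=\tr(\dot e_k(g)^\circ\dot e_l(g)^\circ)$, and
\[
\Delta\Tr g^n=-n\sum_{j=0}^{n-1}\Tr g^j\Tr g^{n-j}+n^2\tr g^n.
\]

Let $\chi_1$ be a fixed smooth cutoff function of $Y/M^{K_1+1}$, equal to $1$ on $[0,1]$ and supported in $[0,2]$. If $\delta$ is small, then $\Gamma\geq I/2$ on the support of $\chi_1$. There the vector fields
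\[
U_k=N^{-1}\sum_l(\Gamma^{-1})_{kl}\nabla T_l
\]
satisfy $U_k\cdot\nabla T_l=\delta_{kl}$. We have $|U_k|+|\nabla\Gamma_{kl}|\leq M^KN^{-1/2}$, and \eqref{gamma} then gives $|\dv U_k|\leq M^K$ for the Riemannian divergence. Also $|\nabla\chi_1|\leq M^KN^{1/2}$, while Theorem \ref{thm:fisher} gives $\int|\nabla\tilde f|\,dg\leq MN^{1/2}$. Hence, for smooth bounded $F$,
\[
\Big|\int\partial_kF(\mathbf T)\chi_1\tilde f\,dg\Big|=\Big|\int F(\mathbf T)\dv(\chi_1\tilde fU_k)\,dg\Big|\leq M^K\|F\|_\infty .
\]
The cutoff removes mass at most $1/M$. Let $\gamma_*$ be the centered Gaussian law on $\mathbb R^{2M}$ with covariance $N^{-2/3}I$. We conclude that
\begin{equation}\label{smooth}
\|\pi-\pi*\gamma_*\|\leq M^KN^{-1/3}+2/M .
\end{equation}
The same argument applies to $\pi_0$.

Now we compare with Gaussian laws. Since
\[
\Tr\Phi_N(C)^n=e^{-inZ(\psi_0)/N}Z(e^{in\varphi}),
\]
the estimate \eqref{lin} gives $\E|\mathbf T(\Phi_N(C))-T'|\leq M^K/N$. Let $G$ be an independent centered Gaussian vector whose covariance is the upper left $2M\times2M$ block of $I+\cK_N$. This block is at least $cI$, by Lemma \ref{lem:pos}. Differentiate $\E F(tT'+\sqrt{1-t^2}\,G)$ in $t$. Lemma \ref{lem:stein} and Gaussian integration by parts yield
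\[
|\E F(T')-\E F(G)|\leq M^KN^{-1}\|F\|_{C^2}.
\]
Convolving a function bounded by $1$ with $\gamma_*$ gives a function of $C^2$ norm at most $M^KN^{2/3}$. Convolving the law of $G$ with $\gamma_*$ changes it by $o(1)$. Together with \eqref{smooth}, this shows for small $\delta$ that $\pi$ is within $o(1)$ of the law of $G$.

Let $\gamma_M$ be the standard Gaussian law on $\mathbb R^{2M}$, and let $\cD_M$ be the $\gamma$-conditional expectation of $\cD$ given the first $2M$ coordinates. Since $\cK_N\to\cK$ in Hilbert--Schmidt norm, we have proved the first of the two limits
\begin{equation}\label{tv}
\|\pi-\cD_M\gamma_M\|\to0,\qquad\|\pi_0-\gamma_M\|\to0 .
\end{equation}
The second is proved in the same way. The Stein identity for $\pi_0$ follows from \eqref{gamma} and
\[
\int\big(F(\mathbf T)\Delta T_k+\nabla F(\mathbf T)\cdot\nabla T_k\big)\,dg=0.
\]
(For $U(N)$, much sharper forms of the second limit are known \cite{JL}.)

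For fixed $R$, \eqref{suff} and \eqref{tv} give
\[
\int\big|\tilde f-\min(\cD_M(\mathbf T),R)\big|\,dg\leq\int(\cD-R)_+\,d\gamma+o(1).
\]
They also show that $\{\cD_M(\mathbf T)>R\}$ has Haar measure at most $1/R+o(1)$. Hence the $\tilde f$ are uniformly integrable, and $\tilde f-\cD_M(\mathbf T)\to0$ in measure. The function $\cD_M$ is given by the formula for $\cD$, with $\cK$ truncated to its first $2M$ rows and columns. Since $|T_k|\leq2N$, \eqref{Kdecay} gives
\[
|\log\cD_M(\mathbf T)-\log\cD(T)|\leq KN^2e^{-cM}.
\]
Finally, $\int T_k^2\,dg\leq Kk^2$, so $\log\cD(T)$ is tight under the Haar measure. This proves (1).

Uniform integrability gives one direction of (2). The tightness of $\log f_N$ under the Haar measure, which follows from what was just shown, gives the other. Assertion (3) follows from \eqref{suff} and \eqref{tv}.
\end{proof}

\begin{remark}
In the original coordinates, the density of $AB$ is
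\[
(1+o(1))\,J_N(g)\,\cD\big(T(\Phi_N(g))\big)
\]
on a set of probability tending to one. The assumption on atoms cannot be dropped. If $A$ and $B$ are traceless involutions, then $\nu$ is uniform, but $AB$ is conjugate to its inverse, so its law is singular for $N\geq3$.
\end{remark}

\section{universality, free entropy and convergence to the Haar measure}

Recall that the free entropy of a law $\mu$ on $\T$ is
\[
\Sigma(\mu)=\iint\log|\zeta-\zeta'|\,d\mu(\zeta)\,d\mu(\zeta').
\]
We write $O_{\PP}(1)$ for a tight sequence of random variables. The \emph{unfolded gaps} of $C$ are the numbers $2\pi\nu_N(I)$, where $I$ runs over the arcs between consecutive eigenvalues.

\begin{cor}\label{cor:FHK}
Assume \eqref{H}, and put $\ell_N=\log N-\frac34\log\log N$.
\begin{enumerate}[$(1)$]
\item We have
\[
\max_{z\in\T}\Big(\log|\det(z-C)|-N\int\log|z-\zeta|\,d\nu_N(\zeta)\Big)=\ell_N+O_{\PP}(1).
\]
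\item The supremum of $|\Tr1_I(C)-N\nu_N(I)|$ over all arcs $I$ is $\frac2\pi\ell_N+O_{\PP}(1)$.
\item The smallest unfolded gap is $N^{-4/3}e^{O_{\PP}(1)}$. The largest is asymptotic in probability to $\sqrt{32\log N}/N$.
\item The density $p_N$ of $C$ relative to the Haar measure satisfies
\[
\log p_N(C)=-N^2\Sigma(\nu_N)+N\,O_{\PP}(1).
\]
\end{enumerate}
\end{cor}

\begin{proof}
For a Haar matrix in $U(N)$, with the uniform law in place of $\nu_N$, assertions (1) and (2) are proved in \cite{CMN}, and (3) in \cite{BAB}. These statistics are invariant under rotation, so the same assertions hold in $SU(N)$. By contiguity they hold for $\Phi_N(C)$. This gives (2) and (3). For (1), note that
\[
\log|\det(e^{i\theta}-C)|=\sum_j\log|e^{i\varphi(\theta)}-e^{i\varphi(\theta_j)}|-\sum_j\Theta(\theta,\theta_j),
\]
and use \eqref{pot} and \eqref{lin}. For (4), we have $p_N=J_N\cdot(f_N\circ\Phi_N)$, and $\log f_N(\Phi_N(C))$ is tight by Theorem \ref{thm:main}. The claim follows from \eqref{jac}, \eqref{pot} and \eqref{lin}.
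\end{proof}

We turn to longer products. In that setting $\nu_N$ denotes the free convolution of the spectral distributions of all the factors, and $\Phi_N$ and $J_N$ are defined from $\nu_N$ as before.

\begin{prop}\label{prop:k}
Fix $k\geq2$. Let $A_1,\dots,A_k$ be independent and uniformly distributed on conjugacy classes of $SU(N)$, with spectral distributions tending to $\sigma_1,\dots,\sigma_k$. Suppose that \eqref{H} holds for $\mu_1=\sigma_1$ and $\mu_2=\sigma_2\boxtimes\dots\boxtimes\sigma_k$. Then the law of $\Phi_N(A_1\cdots A_k)$ and the Haar measure are mutually contiguous, and Corollary \ref{cor:FHK} holds for $C=A_1\cdots A_k$. If all the $\sigma_j$ equal a law $\sigma$ which is not a point mass, then the hypothesis holds for all sufficiently large $k$.
\end{prop}

\begin{proof}
Put $B=A_2\cdots A_k$, and let $\mu_{2,N}$ be the free convolution of the spectral distributions of these factors. By \eqref{conc} and \eqref{mean}, with probability at least $1-K/R$ the conjugacy class of $B$ satisfies
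\begin{equation}\label{good}
\Big|\tr B^j-\int\zeta^jd\mu_{2,N}\Big|\leq Rj^{s+2}/N,\qquad j\geq1.
\end{equation}
Fix $R$, and condition on any sequence of such classes. Theorem \ref{thm:main} shows that the conditional law of $C$ is mutually contiguous with $J_N'\,dg$, where $J_N'$ is built from the actual spectrum of $B$.

By \eqref{good} and the implicit function theorem, as in Lemma \ref{lem:sub}, the densities $\rho$ that define $J_N'$ and $J_N$ differ by $O(1/N)$ in an annulus. So $\log(J_N'/J_N)$ has bounded partial derivatives in the eigenvalue angles. Its composition with $\Phi_N^{-1}$ is a $K\sqrt N$-Lipschitz function whose exponential has Haar integral one. By \eqref{conc}, this function is sub-Gaussian with bounded constants, and its mean is therefore bounded. Hence $J_N'\,dg$ and $J_N\,dg$ are mutually contiguous.

The sequence of classes and the number $R$ were arbitrary, so the law of $C$ is mutually contiguous with $J_N\,dg$. Mutual contiguity implies that the logarithm of the likelihood ratio is tight. Since \eqref{lin} holds for $k$ factors, the proof of Corollary \ref{cor:FHK} applies.

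For the last assertion, suppose first that $\sigma$ has nonzero mean. By \cite[Theorem 4.4]{AWZ}, for large $n$ the law $\sigma^{\boxtimes n}$ has a continuous density, and these densities converge uniformly to the uniform one. If $\sigma$ has mean zero, then $\sigma^{\boxtimes n}$ is uniform for $n\geq2$. In both cases \eqref{H} holds for large $k$.
\end{proof}

In \cite[Theorem 4.4]{AWZ}, a condition on the first moment alone forces free convolution powers to approach the Haar measure of $\T$. Our last result is the exact counterpart on $SU(N)$, for a fixed number of factors.

\begin{prop}\label{prop:mix}
Fix $k\geq2$, and let $g_N\in SU(N)$. The total variation distance between the Haar measure and the law of a product of $k$ independent uniform conjugates of $g_N$ tends to zero if and only if $N|\tr g_N|^k\to0$ and, when $k=2$, also $\tr g_N^2\to0$.
\end{prop}

\begin{proof}
Write $m=\tr g_N$, and let $C$ be the product. Suppose that the distance tends to zero. Then $\Tr C$ converges in law to a standard complex Gaussian variable. Its centered moments are bounded, by \eqref{conc}. Hence $\E\Tr C=Nm^k\to0$ and $\E(\Tr C)^2\to0$. For $k=2$, Schur's lemma applied to the symmetric and exterior squares gives
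\[
\E(\Tr C)^2=\sum_\pm\frac{N(Nm^2\pm\tr g_N^2)^2}{2(N\pm1)}=(\tr g_N^2)^2+o(1).
\]
So the conditions are necessary.

For the converse we use the following observation. Assume \eqref{H}, and suppose that $\cK=0$ and $\max_{|z|\leq r_0}|\eta|=o(1/N)$. Then $\Theta=o(1/N)$ in $C^1$, so $|\nabla\log J_N|^2=o(N)$ uniformly. The spectral gap of $-\Delta$ is at least $N/2$, whence $J_N^{1/2}\to1$ in $L^2$. By Theorem \ref{thm:main}(3), the law of $AB$ tends to the Haar measure in total variation.

Passing to a subsequence, we may assume that the spectral distributions $\mu_{1,N}$ of $g_N$ converge to a law $\mu_1$. This law has mean zero. So its atoms have mass at most $1/2$, with equality only if it is supported by two antipodal points.

Let $k=2$. The second moment of $\mu_1$ vanishes, so \eqref{H} holds, and $\cK=0$ by the example in Section 2.3. Also $\alpha=\beta\to0$ uniformly, and $h_1'(0)=\tr g_N^2-m^2\to0$. Thus $\alpha=h_1(z\alpha)=m+o(|\alpha|)$. It follows that $\eta=O(|m|^2)$, and the observation applies.

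Let $k\geq3$. By the Schwarz--Pick lemma, $|h_1(w)|\leq|m|+|w|$. We claim that the $h$-transform of $\mu_{1,N}^{\boxtimes j}$ is at most $(2|m|)^j$ in modulus on $|z|\leq1/2$, for $j\geq2$. Apply \eqref{sub} to $\mu_{1,N}$ and $\mu_{1,N}^{\boxtimes(j-1)}$; the transform in question is $\alpha\beta$. For $j=2$ we have $|\alpha|=|\beta|\leq|m|+|\alpha|/2$. For $j>2$, induction gives $|\beta|\leq(2|m|)^{j-1}$, and so $|\alpha|\leq|m|+|\beta|/2\leq2|m|$. This proves the claim.

Now condition on the conjugacy class of the product $B$ of the last $k-1$ factors. By the claim and \eqref{good}, the $h$-transform of its spectral distribution is bounded on $|z|\leq1/2$ by
\[
\varepsilon_N=(2|m|)^{k-1}+N^{-1}O_{\PP}(1).
\]
We have $N\varepsilon_N(|m|+\varepsilon_N)\to0$ in probability, and hence almost surely along a further subsequence. The limit $\mu_2$ is then uniform, so \eqref{H} holds and $\cK=0$. Since $\omega_1,\omega_2\to0$ on $|z|\leq r_0$, we have $|\beta|\leq\varepsilon_N$ and $|\alpha|\leq|m|+r_0\varepsilon_N$ there. Thus $\eta=o(1/N)$. The observation applies to the conditional laws, and bounded convergence completes the proof.
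\end{proof}

\end{document}
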